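\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
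\newcommand{\Om}{\Omega}
\newcommand{\mh}{\widehat{\mu}}

\begin{document}

\title[Hecke translates and the mixed Littlewood conjecture]{On Hecke translates of positive entropy measures and the mixed Littlewood conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first show that the individual Hecke translates of an ergodic measure of positive entropy for the geodesic flow equidistribute in the space of planar lattices. No averaging over the translates is needed, and their degrees may tend to infinity in an arbitrary way.

We apply this to the conjecture of de Mathan and Teuli\'e that
$$\liminf_{q\to\infty}q\,|q|_{\cD}\,\|q\alpha\|_\bZ=0$$
for every real $\alpha$ and every pseudo-absolute value $|\cdot|_\cD$. We prove that outside a single set of Hausdorff and packing dimension zero, the conjecture holds for all $\cD$ simultaneously. This extends the theorem of Einsiedler and Kleinbock on $p$-adic absolute values. Outside the same set, the Lagrange constant $\liminf_{q}q\|qn\alpha\|_\bZ$ of $n\alpha$ tends to zero as $n\to\infty$.
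\end{abstract}

\maketitle

\section{Introduction}

The geodesic flow on $\SL_2(\bR)/\SL_2(\bZ)$ has many compact invariant sets of positive entropy. This reflects the fact that the badly approximable numbers have full Hausdorff dimension. The Hecke correspondences commute with the flow, and on the arithmetic side they include the maps $\alpha\mapsto n\alpha$. One expects that a geodesic and infinitely many of its Hecke translates can rarely stay in one compact set.

When the translates form a semigroup, this is a question about a higher rank diagonal action. By averaging over the semigroup one constructs an invariant measure, and measure rigidity applies \cite{Lin06,EKL06,EK07}. For a sparse family of translates, or one involving infinitely many primes, the averages need not acquire any invariance.

The aim of this paper is to treat arbitrary infinite families. We use height functions, as in Kim's work on higher rank actions \cite{Kim24}. As an application, we show that the exceptions to the mixed Littlewood conjecture, in its full generality, form a set of dimension zero.

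\subsection{Hecke translates along a single prime}
We first fix the setting and recall what is known. Let $G=\SL_2(\bR)$ and $\Gamma=\SL_2(\bZ)$. Let $X=G/\Gamma$ be the space of unimodular lattices in $\bR^2$, with Haar probability measure $m_X$. Put
$$a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad a=a_1,\qquad U=\{u_s:s\in\bR\}.$$
A single Hecke neighbour of a lattice is specified by a level structure. We therefore work on
$$\Om=\big(G\times \SL_2(\Zh)\big)/\Gamma\cong\SL_2(\mathbb A)/\SL_2(\bQ),$$
on which $G$ acts from the left. Let $\pi:\Om\to X$ be the natural projection.

\begin{defi}
An open subgroup $L\le\Zh^2$ is \emph{primitive} if $\Zh^2/L$ is cyclic. We write $\deg L$ for its index and define
$$\pi_L:\Om\to X,\qquad \pi_L\big((g,k)\Gamma\big)=(\deg L)^{-1/2}\,g\,(\bZ^2\cap k^{-1}L).$$
The \emph{Hecke translates} of a measure $\mu$ on $\Om$ are the measures $(\pi_L)_*\mu$.
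\end{defi}

The maps $\pi_L$ are continuous and $G$-equivariant. As $L$ runs over the primitive subgroups of degree $n$, the points $\pi_L(\om)$ run over the Hecke neighbours of $\pi(\om)$ of degree $n$.

The average over \emph{all} neighbours of degree $n$ equidistributes as $n\to\infty$ \cite{COU01}. Individual neighbours are harder to control. Lindenstrauss \cite{Lin06} proved that a flow invariant measure is the Haar measure if it is Hecke recurrent at a prime $p$ and almost all of its ergodic components have positive entropy. Einsiedler and Kleinbock \cite{EK07} applied this to averages over the translates of degrees $1,p,p^2,\dots$. Aka and Shapira \cite{AS18} studied the translates of closed geodesics along finitely many primes. See \cite{AGC26} for recent work on Hecke neighbours and continued fraction patterns, and \cite{JR95} for the analogous problem on the circle.

\subsection{Arbitrary Hecke translates}
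Our first main result requires neither an average nor a condition on the degrees.

\begin{thm}\label{thm:equi}
Let $\mu$ be an $a$-invariant and ergodic probability measure on $\Om$ with $h_{\pi_*\mu}(a)>0$. Then $(\pi_L)_*\mu\to m_X$ in the weak-$*$ topology as $\deg L\to\infty$.
\end{thm}

The entropy assumption cannot be omitted. Indeed, if $m^2-2n^2=-1$, then $n\sqrt2=[m;2m,2m,\dots]$. So a single closed geodesic has infinitely many translates that do not equidistribute; compare \cite{AS18}.

\subsection{The mixed Littlewood conjecture}
Let $\cD=(n_k)_{k\ge0}$ be a strictly increasing sequence of integers with $n_0=1$ and $n_k\mid n_{k+1}$. Its \emph{pseudo-absolute value} is $|q|_\cD=\min\{n_k^{-1}:n_k\mid q\}$ for $q\in\bN$. The mixed Littlewood conjecture of de Mathan and Teuli\'e \cite{MT04} asserts that
\begin{equation}\label{eq:MLC}
\liminf_{q\to\infty}q\,|q|_\cD\,\|q\alpha\|_\bZ=0
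\end{equation}
for every $\alpha\in\bR$ and every $\cD$. Here $\|\cdot\|_\bZ$ is the distance to $\bZ$.

De Mathan and Teuli\'e proved \eqref{eq:MLC} for quadratic $\alpha$ when the ratios $n_{k+1}/n_k$ are bounded. For $n_k=p^k$, Einsiedler and Kleinbock \cite{EK07} showed that the exceptions have Hausdorff dimension zero. In the same case, Badziahin, Bugeaud, Einsiedler and Kleinbock \cite{BBEK15} showed that the continued fraction of an exception has subexponential complexity. Harrap and Haynes \cite{HH13} treated pseudo-absolute values with bounded ratios in the presence of an additional $p$-adic factor. Recent work on the $p$-adic case includes \cite{AGVY26,BPZ26}. We know of no earlier theorem giving dimension zero for general $\cD$, for instance for $n_k=(k+1)!$.

The conjecture is closely tied to the Lagrange constant $c(\alpha)=\liminf_{q\to\infty}q\|q\alpha\|_\bZ$. Einsiedler, Fishman and Shapira \cite{EFS11} proved that $\inf_n c(n\alpha)=0$ for every $\alpha$. This led Bugeaud to the following question.

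\begin{ques}[\cite{Bug14,Bug15}]\label{ques}
Does $c(n\alpha)$ tend to $0$ as $n\to\infty$ for every badly approximable $\alpha$?
\end{ques}

Let $\alpha=[b_0;b_1,b_2,\dots]$ have bounded partial quotients, and let $p(k,\alpha)$ be the number of distinct blocks of length $k$ in $b_1b_2\cdots$. The \emph{entropy} of $\alpha$ is $\lim_k\frac1k\log p(k,\alpha)$. We denote by $\cZ$ the set of irrationals with bounded partial quotients and zero entropy.

\begin{thm}\label{thm:lagrange}
If $\alpha\in\bR\setminus\cZ$, then $c(\frac mn\alpha)\to0$ as $mn\to\infty$, where $m,n$ run over coprime positive integers. In particular, Question \ref{ques} has a positive answer for every $\alpha\notin\cZ$.
\end{thm}

\begin{thm}\label{thm:MLC}
If $\alpha\in\bR\setminus\cZ$, then \eqref{eq:MLC} holds for every $\cD$. Consequently the set
$$\Xi=\{\alpha\in\bR:\eqref{eq:MLC}\text{ fails for some }\cD\}$$
has Hausdorff and packing dimension zero.
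\end{thm}

There are uncountably many sequences $\cD$, and Theorem \ref{thm:MLC} bounds the union of all their exceptional sets. Our method says nothing about the numbers in $\cZ$, so it does not decide whether $\Xi$ is empty.

\subsection{Discussion of the proofs}
In \cite{Kim24}, Kim studies a limit of averages over a commuting family of translates by flowing each translate in an expanding direction and using two kinds of height functions. The first measures depth in the cusp, and its contraction prevents the loss of all the mass. The second compares a trajectory with a reference trajectory, and its contraction prevents the limit from degenerating. Rigidity then identifies the limit. Our proof has a similar outline, although no result of \cite{Kim24} is used. Height functions of both kinds also appear in the theory of random walks \cite{EM04,BQ11}.

Our height functions measure the depth of $\pi_L(\om)$ in the cusp, and its closeness to a second translate $\pi_{L'}(\om)$, which serves as the reference trajectory. The contraction inequalities of \cite{Kim24} are averages against Lebesgue measure on a unipotent group. We average instead against the conditional measures of $\mu$ along $U$. These may be very singular, but they do not depend on $L$. Hence the contraction is uniform over all $L$ and $L'$.

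The rigidity step is different from that of \cite{Kim24}, since the averaged measure has no extra invariance. We take the limit \emph{before} integrating over $\Om$. For suitable subsequences,
$$\eta_\om=\lim_{k\to\infty}\frac1{N_k}\sum_{n\le N_k}\delta_{\pi_{L_n}(\om)}$$
exists almost everywhere. It satisfies $\eta_{g\om}=g_*\eta_\om$ for all $g\in G$, because every term does. The first height function shows that $\eta_\om$ is a probability measure, and the second shows that it has no atoms.

It remains to prove that such an equivariant family equals $m_X$. Two nearby points of $\eta_\om$ lie over the same $\om$. They can therefore be moved by the same typical element of $U$, and this shears them apart along $U$. The argument is a relative version of Lindenstrauss's low entropy method \cite{Lin06}, which builds on Ratner's work \cite{Rat83}. It is also a simple case of the drift argument of Benoist and Quint \cite{BQ11}; see also \cite{BRH17}. The absence of atoms in $\eta_\om$ replaces Hecke recurrence.

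\subsection{Structure of the paper}
In Section~2 we show that the conditional measures of $\mu$ along $U$ do not concentrate near zeros of quadratic polynomials. In Section~3 we introduce the height functions and prove their contraction (Proposition \ref{prop:contraction}). Section~4 contains the rigidity of equivariant families (Proposition \ref{prop:rigid}). We prove Theorem \ref{thm:equi} in Section~5, and Theorems \ref{thm:lagrange} and \ref{thm:MLC} in Section~6.

\section{Conditional measures along horocycles}

\subsection{Notations}
Throughout Sections 2--5 we fix $\mu$ as in Theorem \ref{thm:equi} and put $h=h_{\pi_*\mu}(a)$, so that $0<h<\infty$. We have $a_tu_sa_{-t}=u_{e^ts}$.

A lattice with periodic $U$-orbit contains a nonzero horizontal vector, so it diverges under $a^{-1}$. By Poincar\'e recurrence, such lattices form a null set for every $a$-invariant probability measure on $X$.

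We let $G$ act on $\bR^2$ in the standard way, and on $\mathfrak{sl}_2(\bR)$ by conjugation. Elements of these spaces are written $w=(w_+,w_-)$ and $w=\left(\begin{smallmatrix}w_0&w_+\\w_-&-w_0\end{smallmatrix}\right)$, and $\|w\|$ is the largest absolute value of an entry. For a polynomial $q$, $\|q\|$ is the largest absolute value of a coefficient. In $\mathfrak{sl}_2(\bR)$ we have
\begin{equation}\label{eq:Ad}
u_s\cdot w=\begin{pmatrix}w_0+sw_-&w_+-2sw_0-s^2w_-\\w_-&-w_0-sw_-\end{pmatrix}.
\end{equation}
In both representations, $q_w(s):=(u_s\cdot w)_+$ is a polynomial of degree at most $2$, and
\begin{equation}\label{eq:norms}
\|q_w\|\ge\|w\|,\qquad\|u_s\cdot w\|\le(1+|s|)^2\|w\|.
\end{equation}

\subsection{A subordinate partition}
We use the following standard result \cite[Proposition 9.2]{MT94}; see also \cite[\S7]{EL10}. For the ergodic measure $\pi_*\mu$ there is a measurable partition $\cQ$ of $X$ such that
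\begin{itemize}
\item almost every atom of $\cQ$ is a bounded piece of a $U$-orbit,
\item $a^{-1}\cQ$ refines $\cQ$,
\item $H_{\pi_*\mu}(a^{-1}\cQ\mid\cQ)=h$.
\end{itemize}
We lift each atom along $U$-orbits to obtain a partition $\cP$ of $\Om$. Thus, up to a null set,
$$\cP(\om)=\{u_s\om:u_s\pi(\om)\in\cQ(\pi(\om))\}.$$
Clearly $a^{-1}\cP$ refines $\cP$.

\begin{lem}\label{lem:nonatomic}
The partition $\cP$ is measurable, and almost all conditional measures of $\mu$ on its atoms are non-atomic.
\end{lem}
\begin{proof}
We regard $\cQ$ also as a partition of $\Om$, and fix a Borel trivialization $\Om\cong X\times\SL_2(\Zh)$ coming from a section of $G\to X$. Mark a point on the $U$-orbit of each atom of $\cQ$, for instance the barycentre of its conditional measure. Let $\mathsf k(\om)\in\SL_2(\Zh)$ be the fibre coordinate of the point of $U\om$ lying over the marked point of $\cQ(\pi(\om))$. Then $\cP$ is generated by $\cQ$ and $\mathsf k$, so it is measurable.

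Let $\cF_N$ be the finite partition given by $\mathsf k\bmod N$, and put $\cP_N=\cQ\vee\cF_N$. This is the lift of $\cQ$ along $U$-orbits to the cover of level $N$. Hence $a^{-n}\cP_N=a^{-n}\cQ\vee\cP_N$ for all $n\ge1$, and
$$nH_\mu(a^{-1}\cQ\mid\cP_N)=H_\mu(a^{-n}\cP_N\mid\cP_N)=H_\mu(a^{-n}\cQ\mid\cQ\vee\cF_N)\ge nh-\log\#\cF_N.$$
Letting $n\to\infty$ gives $H_\mu(a^{-1}\cQ\mid\cQ\vee\cF_N)=H_\mu(a^{-1}\cQ\mid\cQ)$. So $\cF_N$ and $a^{-1}\cQ$ are conditionally independent given $\cQ$. As this holds for every $N$, the same is true of $\mathsf k$ and $a^{-1}\cQ$. Therefore
$$H_\mu(a^{-1}\cP\mid\cP)=H_\mu(a^{-1}\cQ\mid\cP)=h.$$

Let $\mu^\cP_\om$ be the conditional measure on $\cP(\om)$. The quantity $-\log\mu^\cP_\om\big((a^{-n}\cP)(\om)\big)$ is the $n$-th Birkhoff sum of a function of integral $h>0$. It tends to infinity almost everywhere, so $\mu_\om^\cP(\{\om\})=0$ for almost every $\om$. The lemma follows.
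\end{proof}

Let $\nu_\om$ be the compactly supported probability measure on $\bR$ whose image under $s\mapsto u_s\om$ is $\mu_\om^\cP$. For $n\ge0$ let $\nu^n_\om$ be the image of $\nu_{a^{-n}\om}$ under $s\mapsto e^ns$. It describes in the same way the conditional measure on the atom of $a^n\cP$ containing $\om$.

\begin{lem}[Non-concentration]\label{lem:good}
For every $\eps>0$ there are $0<\kappa<1$ and a Borel set $\Om_\eps$ with $\mu(\Om_\eps)>1-\eps$ such that the following holds for $\om\in\Om_\eps$. The measure $\nu_\om$ is supported in $[-\kappa^{-1},\kappa^{-1}]$, and
$$\nu_\om\{s:|q(s)|<\kappa\|q\|\}\le\eps$$
for every nonzero real polynomial $q$ of degree at most $2$.
\end{lem}
\begin{proof}
Let $\nu$ be a non-atomic, compactly supported probability measure. Then $\sup_{\|q\|=1}\nu\{|q|<\kappa\}\to0$ as $\kappa\to0$. Otherwise, by compactness, $\nu$ would charge the zero set of a nonzero polynomial. Thus, by Lemma \ref{lem:nonatomic}, almost every $\om$ satisfies both conditions for all small $\kappa$. The conditions are measurable, since it suffices to check polynomials with rational coefficients.
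\end{proof}

\section{Height functions for Hecke translates}

\subsection{Construction of the height functions}
Two distinct sublattices of $\bZ^2$ with cyclic quotients are never homothetic. Hence
\begin{equation}\label{eq:distinct}
\pi_L(\om)\neq\pi_{L'}(\om)\qquad\text{for all }\om\in\Om\text{ and }L\ne L'.
\end{equation}
We attach to $\om\in\Om$ the sets
\begin{align*}
D_L(\om)&=\{\text{primitive vectors of }\pi_L(\om)\}\subset\bR^2,\\
D_{L,L'}(\om)&=\{\gamma-\tfrac12\tr(\gamma)I:\ \gamma\in G,\ \gamma\pi_L(\om)=\pi_{L'}(\om)\}\subset\mathfrak{sl}_2(\bR)\qquad(L\ne L').
\end{align*}
Let $D$ denote any one of these families. Then $D(\om)$ is nonempty and symmetric, and $D(g\om)=g\cdot D(\om)$ for $g\in G$. If $w$ is the traceless part of $\gamma\in G$, then
\begin{equation}\label{eq:trace}
(\tfrac12\tr\gamma)^2=1-\det w.
\end{equation}
It follows that $D(\om)$ has only finitely many points in each bounded set. By \eqref{eq:distinct} it does not contain $0$. So we may define
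$$\hgt_D(\om)=-\log\min\{\|w\|:w\in D(\om)\}.$$
This function satisfies the Lipschitz property
\begin{equation}\label{eq:lip}
|\hgt_D(a^T\om)-\hgt_D(\om)|\le T\qquad(T\in\bN).
\end{equation}
For $0<r<1$, let $Z(D,r)$ be the set of $\om$ such that $D(\om)$ contains at most one pair $\pm w$ with $\|w\|<r$.

\subsection{Contraction}
The point of the next proposition is that $T$ does not depend on $D$.

\begin{prop}[Contraction for $\hgt_D$]\label{prop:contraction}
For every $\eps>0$ there is $T\in\bN$ with the following property. For every $D$ and every $0<r<1$ there is a set $B$ with $\mu(B)\le2\eps$ such that
$$\hgt_D(a^T\om)\le\hgt_D(\om)-T/4$$
whenever $\om\in Z(D,r)\setminus B$ and $\hgt_D(\om)>2T+\log(1/r)$.
\end{prop}
\begin{proof}
Take $\kappa$ and $\Om_\eps$ from Lemma \ref{lem:good}, and choose $T$ with $e^{T/4}\ge4\kappa^{-3}$. Let $Z'$ be the set of $\om\in Z(D,r)$ with $\hgt_D(\om)>2T+\log(1/r)$. For $\om\in Z'$, the set $D(\om)$ has a pair $\pm w(\om)$ of norm less than $re^{-2T}$, and its other elements have norm at least $r$. Put
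$$B=\{\om\in Z':|w(\om)_+|<e^{-T/4}\|w(\om)\|\}.$$

Let $\om\in B\cap\Om_\eps$ and $w=w(\om)$. Suppose that $u_s\om\in B$ with $|s|\le\kappa^{-1}$. By \eqref{eq:norms} we have $\|u_s\cdot w\|\le4\kappa^{-2}\|w\|<r$, so $w(u_s\om)=\pm u_s\cdot w$. Hence
$$|q_w(s)|<e^{-T/4}\cdot4\kappa^{-2}\|w\|\le\kappa\|q_w\|.$$
Lemma \ref{lem:good} now gives $\mu_\om^\cP(B)\le\eps$. Thus every atom of $\cP$ that meets $B\cap\Om_\eps$ gives $B$ conditional measure at most $\eps$. It follows that $\mu(B\cap\Om_\eps)\le\eps$ and $\mu(B)\le2\eps$.

Now let $\om\in Z'\setminus B$ and $w=w(\om)$. Then $\|a^T\cdot w\|\ge e^{T/2}|w_+|\ge e^{T/4}\|w\|$. Every $w'\in D(\om)$ other than $\pm w$ satisfies $\|a^T\cdot w'\|\ge re^{-T}\ge e^{T}\|w\|$. This proves the inequality.
\end{proof}

\begin{prop}\label{prop:tail}
For every $\eps>0$ and $0<r<1$ there is $R>0$ such that, for every $D$,
$$\mu\{\hgt_D>R\}\le14\eps+5\mu(\Om\setminus Z(D,r)).$$
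\end{prop}
\begin{proof}
Take $T$ and $B$ from Proposition \ref{prop:contraction}. Put $B'=B\cup(\Om\setminus Z(D,r))$, $\ell_0=2T+\log(1/r)$ and $J=\lceil1/\eps\rceil$. By the pigeonhole principle there is $\ell=\ell_0+2Tj$, with $0\le j<J$, such that
$$\mu\{\ell-T<\hgt_D\le\ell+T\}\le\eps.$$
Let $\Phi=\max(\hgt_D,\ell)$ and $\Delta=\Phi\circ a^T-\Phi$. By \eqref{eq:lip} we have $|\Delta|\le T$. Truncating $\Phi$ from above and using dominated convergence, we find that $\int\Delta\,d\mu=0$.

We have $\Delta=0$ on $\{\hgt_D\le\ell-T\}$, and $\Delta\le-T/4$ on $\{\hgt_D>\ell+T\}\setminus B'$. The rest of $\Om$ has measure at most $\mu(B')+\eps$. Therefore
$$\tfrac14\big(\mu\{\hgt_D>\ell+T\}-\mu(B')\big)\le\mu(B')+\eps.$$
The proposition follows with $R=\ell_0+2TJ$.
\end{proof}

\begin{cor}\label{cor:uniform}
Let $\eps>0$.
\begin{enumerate}
\item There is a compact set $K\subset X$ with $\mu\{\om:\pi_L(\om)\notin K\}\le\eps$ for all $L$.
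\item There is an open neighbourhood $\cO$ of the diagonal in $X\times X$ with $\mu\{\om:(\pi_L(\om),\pi_{L'}(\om))\in\cO\}\le\eps$ for all $L\ne L'$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) A unimodular lattice has no two independent vectors of norm less than $\frac12$, so $Z(D_L,\frac12)=\Om$. Apply Proposition \ref{prop:tail} and Mahler's criterion.

(2) Choose $K$ as in (1), with $\eps/10$ in place of $\eps$. Suppose that $\gamma$ and $\gamma'$ both map $\pi_L(\om)\in K$ to $\pi_{L'}(\om)$, and that their traceless parts have norm less than $r$. By \eqref{eq:trace}, $\gamma^{-1}\gamma'$ is within $O(r)$ of $\pm I$, and it stabilizes a point of $K$. If $r$ is small in terms of $K$, this forces $\gamma'=\pm\gamma$. Hence $\mu(\Om\setminus Z(D_{L,L'},r))\le\eps/10$ for all $L\neq L'$. Take $R$ from Proposition \ref{prop:tail}, applied with $\eps/28$, and put
$$\cO=\{(x,\gamma x):x\in X,\ \gamma\in G,\ \|\gamma-\tfrac12\tr(\gamma)I\|<e^{-R}\}.\qedhere$$
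\end{proof}

\section{Rigidity of equivariant families}

The goal of this section is the following proposition.

\begin{prop}\label{prop:rigid}
Let $\om\mapsto\eta_\om$ be a Borel map from a $G$-invariant conull subset of $\Om$ to the non-atomic probability measures on $X$. Suppose that $\eta_{g\om}=g_*\eta_\om$ for all $g\in G$. Then $\eta_\om=m_X$ for almost every $\om$.
\end{prop}

\subsection{The joint measure}
We write points of $\Om\times X$ as $y=(\om,x)$ and let $G$ act diagonally. The probability measure
$$\mh=\int\delta_\om\otimes\eta_\om\,d\mu(\om)$$
is $a$-invariant. It need not be ergodic. For bounded Borel $f$ and $n\ge0$, put
$$P_nf(y)=\int f(u_sy)\,d\nu^n_\om(s).$$

\begin{lem}[Maximal inequality]\label{lem:max}
For every Borel set $E\subset\Om\times X$ we have $\mh\{\sup_nP_n1_E>\frac14\}\le4\mh(E)$.
\end{lem}
\begin{proof}
Lift $a^n\cP$ to $\Om\times X$ along the diagonal $U$-orbits. As in Lemma \ref{lem:nonatomic}, the lifted partitions are measurable, and they become coarser as $n$ increases. The operator $P_n$ integrates against a probability measure carried by the atom of $y$ and depending only on that atom. Moreover, equivariance gives
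$$\int P_nf\,d\mh=\iiint f(u_s\om,x)\,d\eta_{u_s\om}(x)\,d\nu_\om^n(s)\,d\mu(\om)=\int f\,d\mh.$$
So $P_n$ is the conditional expectation onto the $n$-th partition, and Doob's inequality applies.
\end{proof}

\begin{lem}\label{lem:orbit}
We have $\eta_\om(Ux)=0$ for $\mh$-almost every $(\om,x)$.
\end{lem}
\begin{proof}
Let $m(R)=\int\eta_\om\{u_sx:|s|\le R\}\,d\mh(\om,x)$. Invariance under $a$ gives $m(eR)=m(R)$. Since the $\eta_\om$ have no atoms, $m(R)\to0$ as $R\to0$. Hence $m$ vanishes identically.
\end{proof}

\subsection{Leafwise measures in the fibres}
Let $v_\sigma(\om,x)=(\om,u_\sigma x)$. This action of $\bR$ is free on $\mh$-almost every orbit. Let $\lambda_y$ be the leafwise measures of $\mh$ for it; see \cite[\S\S3--4]{Lin06} and \cite[\S6]{EL10}. They are Radon measures on $\bR$, normalized by $\lambda_y([-1,1])=1$, and they depend measurably on $y$ in the vague topology. Since $v_\sigma$ preserves the fibres, $\lambda_{(\om,x)}$ is almost surely the leafwise measure of $\eta_\om$ along $U$ at $x$. In particular, $\eta_\om$ is almost surely $U$-invariant if $\lambda_y$ is almost surely Lebesgue measure. (Here and below we ignore the normalization of Lebesgue measure.)

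\begin{lem}\label{lem:leaf}
There is an $a$-invariant conull Borel set $Y\subset\Om\times X$ such that the following hold for $y\in Y$.
\begin{enumerate}
\item If $v_\sigma y\in Y$, then $\lambda_{v_\sigma y}$ is proportional to the translate of $\lambda_y$ by $-\sigma$.
\item $\lambda_{ay}$ is proportional to the image of $\lambda_y$ under $\sigma\mapsto e\sigma$.
\item For every $n\ge0$, we have $\lambda_{u_sy}=\lambda_y$ for $\nu_\om^n$-almost every $s$.
\item If $\lambda_y$ is proportional to a nontrivial translate of itself, then it is Lebesgue measure.
\end{enumerate}
\end{lem}
\begin{proof}
It suffices to obtain each property on a conull set. Properties (1) and (2) are standard properties of leafwise measures, proved in the references above.

(3) Call $\om$ good if $\lambda_{(\om,\cdot)}$ is a system of leafwise measures for $\eta_\om$. For almost every $\om$ and $\nu^n_\om$-almost every $s$, both $\om$ and $u_s\om$ are good. The map $x\mapsto u_sx$ commutes with $U$ and takes $\eta_\om$ to $\eta_{u_s\om}$. Hence $\lambda_{(u_s\om,u_sx)}=\lambda_{(\om,x)}$ for $\eta_\om$-almost every $x$. Now apply Fubini's theorem.

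(4) The translations that preserve $\lambda_y$ up to a scalar form a closed subgroup $S_y\le\bR$. By (2) we have $S_{ay}=eS_y$. Poincar\'e recurrence then shows that, almost surely, $S_y$ is not infinite cyclic. If $S_y=\bR$, then $\lambda_y$ is proportional to $e^{b(y)\sigma}d\sigma$, where $b(ay)=b(y)/e$. A second use of recurrence gives $b(y)=0$ almost surely.
\end{proof}

\subsection{Shearing}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Let $Y_0$ be the set of $y\in Y$ for which $\lambda_y$ is not Lebesgue measure. It is $a$-invariant. We will show that $\mh(Y_0)=0$, so that $\eta_\om$ is almost surely $U$-invariant. By Dani's theorem \cite{Dan78}, the ergodic $U$-invariant probability measures on $X$ are $m_X$ and the measures on periodic orbits. As noted in \S2.1, the periodic orbits are null for the $a$-invariant measure $\int\eta_\om\,d\mu$. So the proposition will follow.

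Suppose that $\mh(Y_0)>0$, and fix $0<\eps<\mh(Y_0)/100$. Take $\kappa$ and $\Om_\eps$ from Lemma \ref{lem:good}.

\textbf{Step 1. Choice of nearby points.}
By Lusin's theorem there is a compact set $C\subset Y$, with $\mh(C)>1-\eps$, on which $y\mapsto\lambda_y$ and $1_{Y_0}$ are continuous. Let
$$C'=\big\{y\in C:\ \om\in\Om_\eps,\ \sup_nP_n1_{C^c}(y)\le\tfrac14\big\}.$$
By Lemma \ref{lem:max}, $\mh(C')\ge1-6\eps$. Let $Y_1$ be the set of $y\in Y_0$ such that
\begin{equation}\label{eq:density}
\#\{0\le t<N:a^{-t}y\notin C'\}\le N/10\qquad\text{for all }N\in\bN,
\end{equation}
where $t$ runs over integers. The maximal ergodic theorem gives $\mh(Y_1)\ge\mh(Y_0)-60\eps>0$.

By Lemma \ref{lem:orbit}, we can choose $y=(\om,x)\in Y_1$ such that $\eta_\om(Ux)=0$ and $x$ lies in the support of the restriction of $\eta_\om$ to $\{x':(\om,x')\in Y_1\}$. Hence there is a sequence of points
$$y'=(\om,\exp(w)x)\in Y_1,\qquad w\to0,\qquad(w_0,w_-)\ne(0,0).$$
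We suppress the index of this sequence. All limits below are taken along it.

\textbf{Step 2. Choice of a time.}
For $t\ge0$ put
$$R(t)=\max\big(|w_0|,\,|e^tw_-|^{1/2}\big)^{-1},\qquad n(t)=\lfloor\log R(t)\rfloor,\qquad N=n(0).$$
Then $N\to\infty$. The function $\log R(t)$ is piecewise linear, with slopes $0$ and $-\frac12$. So for integers $0\le t<N$ we have $N/2-1\le n(t)\le N$. Also, the map $t\mapsto t+n(t)$ is at most two-to-one and takes values in $[0,2N)$.

By \eqref{eq:density}, the number of integers $0\le t<N$ for which one of the points
$$a^{-t}y,\qquad a^{-t}y',\qquad a^{-t-n(t)}y$$
lies outside $C'$ is at most $\frac N{10}+\frac N{10}+2\cdot\frac{2N}{10}<N$. Fix $t$ for which all three lie in $C'$, and write $n=n(t)$, $z=a^{-t}y$ and $z'=a^{-t}y'$.

The points $z$ and $z'$ both lie over $a^{-t}\om$. Their $X$-coordinates differ by $\exp(\widetilde w)$, where
$$\widetilde w_+=e^{-t}w_+,\qquad\widetilde w_0=w_0,\qquad\widetilde w_-=e^tw_-.$$
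By the definition of $n$,
\begin{equation}\label{eq:size}
e^{-1}<\max\big(e^n|\widetilde w_0|,\,e^n|\widetilde w_-|^{1/2}\big)\le1.
\end{equation}
As $n\to\infty$, it follows that $\widetilde w\to0$.

\textbf{Step 3. Choice of a unipotent element.}
Put
$$q(\tau)=q_{\widetilde w}(e^n\tau)=\widetilde w_+-2e^n\widetilde w_0\,\tau-e^{2n}\widetilde w_-\,\tau^2.$$
By \eqref{eq:size} we eventually have $e^{-2}\le\|q\|\le2$. Choose $\tau$ at random with law $\nu_{a^{-t-n}\om}$. Then $s=e^n\tau$ has law $\nu^n_{a^{-t}\om}$.

Since $z,z'\in C'$, each of the events $u_sz\notin C$ and $u_sz'\notin C$ has probability at most $\frac14$. Since $a^{-t-n}\om\in\Om_\eps$, we have $|\tau|\le\kappa^{-1}$ almost surely, and the event $|q(\tau)|<\kappa\|q\|$ has probability at most $\eps$. Together with Lemma \ref{lem:leaf}(3), this yields a value of $\tau$ with $|\tau|\le\kappa^{-1}$ and
\begin{equation}\label{eq:choice}
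u_sz,\,u_sz'\in C,\qquad\lambda_{u_sz}=\lambda_z,\qquad\lambda_{u_sz'}=\lambda_{z'},\qquad\kappa e^{-2}\le|q(\tau)|\le6\kappa^{-2}.
\end{equation}
The $X$-coordinates of $u_sz$ and $u_sz'$ differ by $\exp(u_s\cdot\widetilde w)$. By \eqref{eq:Ad} and \eqref{eq:size}, the upper right entry of $u_s\cdot\widetilde w$ is $q(\tau)$, and the other entries have absolute value at most $(1+\kappa^{-1})e^{-n}$.

\textbf{Step 4. Passing to the limit.}
Along a subsequence we have $z\to z_*\in C$, $u_sz\to z_{**}\in C$ and $q(\tau)\to\sigma\ne0$. Then $z'\to z_*$ and $u_sz'\to v_\sigma z_{**}$. In particular $v_\sigma z_{**}\in C$. Continuity on $C$ and \eqref{eq:choice} give
$$\lambda_{z_{**}}=\lambda_{z_*}=\lambda_{v_\sigma z_{**}}.$$
By parts (1) and (4) of Lemma \ref{lem:leaf}, this measure is Lebesgue measure. However, each $z$ lies in the closed set $C\cap Y_0$, so $z_*\in Y_0$. This is a contradiction.
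\end{proof}

\section{Equidistribution of Hecke translates}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
By Corollary \ref{cor:uniform}(1), the measures $(\pi_L)_*\mu$ form a tight family. Let $L_1,L_2,\dots$ be distinct primitive subgroups such that $(\pi_{L_n})_*\mu$ converges to a probability measure $\theta$. We must show that $\theta=m_X$.

Let $(f_j)$ be a dense sequence in $C_0(X)$. After passing to a subsequence, we may assume that $f_j\circ\pi_{L_n}$ converges weakly in $L^2(\mu)$ for each $j$, say to $\overline f_j$. After passing to a further subsequence, we may also assume that
$$\big|\langle f_j\circ\pi_{L_n}-\overline f_j,\ f_j\circ\pi_{L_m}-\overline f_j\rangle\big|\le1/n\qquad\text{whenever }j,m<n.$$
Then, for each $j$, the Ces\`aro means of $f_j\circ\pi_{L_n}$ converge in $L^2(\mu)$. So there are $N_k\to\infty$ such that the vague limit
$$\eta_\om=\lim_{k\to\infty}\frac1{N_k}\sum_{n\le N_k}\delta_{\pi_{L_n}(\om)}$$
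exists for almost every $\om$.

The maps $\pi_{L_n}$ are equivariant. Hence the Borel set on which the limit exists is $G$-invariant, and $\eta_{g\om}=g_*\eta_\om$ there. Dominated convergence gives $\int\eta_\om\,d\mu=\theta$, so almost every $\eta_\om$ is a probability measure.

Given $\eps>0$, take $\cO$ from Corollary \ref{cor:uniform}(2). As $\cO$ is open, Fatou's lemma gives
$$\int(\eta_\om\otimes\eta_\om)(\cO)\,d\mu\le\liminf_{k\to\infty}\frac1{N_k^2}\sum_{n,m\le N_k}\mu\{(\pi_{L_n},\pi_{L_m})\in\cO\}\le\eps.$$
Thus $\eta_\om\otimes\eta_\om$ almost surely gives zero mass to the diagonal, that is, $\eta_\om$ has no atoms.

The set of $\om$ for which $\eta_\om$ is a non-atomic probability measure is $G$-invariant and conull. By Proposition \ref{prop:rigid}, $\eta_\om=m_X$ almost everywhere. Hence $\theta=m_X$.
\end{proof}

\section{The set of exceptions to the mixed Littlewood conjecture}

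\subsection{Dani correspondence}
For $\alpha\in\bR$ put
$$x_\alpha=u_\alpha\bZ^2=\{(p+q\alpha,q):p,q\in\bZ\}\in X,\qquad\om_\alpha=(u_\alpha,I)\Gamma\in\Om.$$
For coprime $m,n\in\bN$, the subgroup $L(m,n)=n\Zh\oplus m\Zh$ is primitive of degree $mn$. From the definition of $\pi_L$ we get
\begin{equation}\label{eq:multiple}
\pi_{L(m,n)}(\om_\alpha)=a_{\log(n/m)}\,x_{m\alpha/n}.
\end{equation}
For $0<c<1$, let $K_c$ be the compact set of lattices with no nonzero vector of norm less than $\sqrt c$.

\begin{lem}\label{lem:dani}
If $c(\alpha)>c$, then $a_tx_\alpha\in K_c$ for all large $t$.
\end{lem}
\begin{proof}
Let $t\ge0$. A nonzero vector $(e^{t/2}(p+q\alpha),e^{-t/2}q)$ of norm less than $\sqrt c$ has $q\ne0$ and $|q|\,|p+q\alpha|<c$. There are only finitely many such pairs $(p,q)$. As $\alpha$ is irrational, each of them gives a long vector when $t$ is large.
\end{proof}

The next lemma is a standard consequence of the coding of geodesics by continued fractions; compare \cite{BBEK15}.

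\begin{lem}\label{lem:entropy}
Let $\alpha$ have bounded partial quotients and positive entropy. Then $a$ has positive topological entropy on the compact set $\cC=\overline{\{a_tx_\alpha:t\ge0\}}$.
\end{lem}
\begin{proof}
The set $\cC$ is compact by Lemma \ref{lem:dani}. Let $p_j/q_j$ be the convergents of $\alpha$. Put $\theta_j=q_j\alpha-p_j$ and $\beta_j=-\theta_j/\theta_{j-1}=[0;b_{j+1},b_{j+2},\dots]$. For odd $j$, the matrix
$$g_j=\begin{pmatrix}q_j\theta_{j-1}&q_j\theta_j\\q_{j-1}/q_j&1\end{pmatrix}$$
belongs to $G$, and $g_j\bZ^2=a_{2\log q_j}x_\alpha\in\cC$. Its entries are bounded by $1$, and $q_j\theta_{j-1}\ge\frac12$. Hence
$$|(g_{j'}g_j^{-1})_{12}|\ge\tfrac14|\beta_j-\beta_{j'}|.$$
If the first $k$ partial quotients of $\beta_j$ and $\beta_{j'}$ do not all agree, the right side is at least $e^{-Mk}$. Here $M$ depends only on the bound for the partial quotients.

Fix $\delta>0$ much smaller than the injectivity radius on $\cC$. By assumption there is $\rho>0$ such that, for large $k$, at least $e^{\rho k}$ distinct blocks $b_{j+1}\cdots b_{j+k}$ occur with $j$ odd. Choose one $j$ for each block. A proportion of these indices, depending only on $\delta$, has all quotients $g_{j'}g_j^{-1}$ within $\delta$ of $I$.

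Conjugation by $a$ multiplies the upper right entry by $e$ and does not increase the other entries. So for each such quotient with $j\ne j'$, there is an integer $0\le i\le Mk$ for which the conjugate by $a^i$ is at distance $\asymp\delta$ from $I$. Thus $\cC$ contains $\gg e^{\rho k}$ points that are pairwise separated, by a fixed distance, within time $Mk$. The entropy is therefore at least $\rho/M$.
\end{proof}

\subsection{Lagrange constants of multiples}

\begin{proof}[Proof of Theorem \ref{thm:lagrange}]
We always have $c(\frac mn\alpha)\le mn\,c(\alpha)$. So we may assume that $c(\alpha)>0$. Since $\alpha\notin\cZ$, it then has bounded partial quotients and positive entropy.

By Lemma \ref{lem:entropy} and the variational principle, $\cC$ carries an $a$-invariant ergodic probability measure of positive entropy. As $\pi$ is proper, the set $\widetilde\cC=\overline{\{a_t\om_\alpha:t\ge0\}}$ is compact and maps onto $\cC$. So this measure lifts to an $a$-invariant ergodic probability measure $\mu$ on $\widetilde\cC$. By invariance, $\mu$ is supported on
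$$\bigcap_{k\ge0}a^k\widetilde\cC=\{\text{limit points of }a_t\om_\alpha\text{ as }t\to\infty\}.$$

Fix $0<c<1$, and suppose that $c(\frac mn\alpha)>c$. By \eqref{eq:multiple} and Lemma \ref{lem:dani}, the map $\pi_{L(m,n)}$ sends all these limit points into $K_c$. Hence $(\pi_{L(m,n)})_*\mu(K_c)=1$. Since $K_c$ is compact and $m_X(K_c)<1$, Theorem \ref{thm:equi} shows that this happens for only finitely many pairs $(m,n)$.
\end{proof}

\subsection{Dimension of the exceptional set}

\begin{proof}[Proof of Theorem \ref{thm:MLC}]
Let $\cD=(n_k)$. If $q=n_kq'$, then $q\,|q|_\cD\,\|q\alpha\|_\bZ\le q'\|q'n_k\alpha\|_\bZ$. Therefore
$$\liminf_{q\to\infty}q\,|q|_\cD\,\|q\alpha\|_\bZ\le\inf_kc(n_k\alpha).$$
For $\alpha\notin\cZ$, the right side vanishes by Theorem \ref{thm:lagrange}. Hence $\Xi\subset\cZ$.

It remains to bound the dimension of $\cZ$. Let $\eps>0$ and $\alpha\in\cZ$. There are $k\in\bN$ and a set $W$ of at most $e^{\eps k}$ blocks of length $k$ such that $b_1b_2\cdots$ is a concatenation of blocks from $W$. For fixed $b_0$, $k$ and $W$, and for every $j\ge1$, the numbers with this property are covered by $e^{\eps kj}$ intervals of length at most $2^{1-kj}$. So they form a set of upper box dimension at most $\eps/\log2$.

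There are only countably many triples $(b_0,k,W)$. Thus the packing dimension of $\cZ$ is at most $\eps/\log2$. Letting $\eps\to0$ completes the proof.
\end{proof}

\begin{thebibliography}{AGVY26}

\bibitem[AGC26]{AGC26} M. Aka and S. Gonen Cohen, \emph{Equidistribution of Hecke neighbours and continued fraction patterns}, arXiv:2611.15558.

\bibitem[AGVY26]{AGVY26} M. Aka, A. Gorodnik, P. Vishe and Y. Yifrach, \emph{The fully inhomogeneous $p$-adic Littlewood conjecture}, arXiv:2609.26137.

\bibitem[AS18]{AS18} M. Aka and U. Shapira, \emph{On the evolution of continued fractions in a fixed quadratic field}, J. Anal. Math. \textbf{134} (2018), 335--397.

\bibitem[BBEK15]{BBEK15} D. Badziahin, Y. Bugeaud, M. Einsiedler and D. Kleinbock, \emph{On the complexity of a putative counterexample to the $p$-adic Littlewood conjecture}, Compos. Math. \textbf{151} (2015), 1647--1662.

\bibitem[BPZ26]{BPZ26} D. Badziahin, V. Pavlenkov and E. Zorin, \emph{Positive logarithmic Hausdorff measures of exceptional sets for the $p$-adic and $t$-adic Littlewood conjectures}, arXiv:2608.22078.

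\bibitem[BQ11]{BQ11} Y. Benoist and J.-F. Quint, \emph{Mesures stationnaires et ferm\'es invariants des espaces homog\`enes}, Ann. of Math. \textbf{174} (2011), 1111--1162.

\bibitem[BRH17]{BRH17} A. Brown and F. Rodriguez Hertz, \emph{Measure rigidity for random dynamics on surfaces and related skew products}, J. Amer. Math. Soc. \textbf{30} (2017), 1055--1132.

\bibitem[Bug14]{Bug14} Y. Bugeaud, \emph{Around the Littlewood conjecture in Diophantine approximation}, Publ. Math. Besan\c{c}on (2014), no.~1, 5--18.

\bibitem[Bug15]{Bug15} Y. Bugeaud, \emph{On the multiples of a badly approximable vector}, Acta Arith. \textbf{168} (2015), 71--81.

\bibitem[COU01]{COU01} L. Clozel, H. Oh and E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. \textbf{144} (2001), 327--351.

\bibitem[Dan78]{Dan78} S. G. Dani, \emph{Invariant measures of horospherical flows on noncompact homogeneous spaces}, Invent. Math. \textbf{47} (1978), 101--138.

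\bibitem[dMT04]{MT04} B. de Mathan and O. Teuli\'e, \emph{Probl\`emes diophantiens simultan\'es}, Monatsh. Math. \textbf{143} (2004), 229--245.

\bibitem[EFS11]{EFS11} M. Einsiedler, L. Fishman and U. Shapira, \emph{Diophantine approximations on fractals}, Geom. Funct. Anal. \textbf{21} (2011), 14--35.

\bibitem[EKL06]{EKL06} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. \textbf{164} (2006), 513--560.

\bibitem[EK07]{EK07} M. Einsiedler and D. Kleinbock, \emph{Measure rigidity and $p$-adic Littlewood-type problems}, Compos. Math. \textbf{143} (2007), 689--702.

\bibitem[EL10]{EL10} M. Einsiedler and E. Lindenstrauss, \emph{Diagonal actions on locally homogeneous spaces}, Clay Math. Proc. \textbf{10} (2010), 155--241.

\bibitem[EM04]{EM04} A. Eskin and G. Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, in: Random walks and geometry, de Gruyter, 2004, 431--444.

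\bibitem[HH13]{HH13} S. Harrap and A. Haynes, \emph{The mixed Littlewood conjecture for pseudo-absolute values}, Math. Ann. \textbf{357} (2013), 941--960.

\bibitem[JR95]{JR95} A. Johnson and D. Rudolph, \emph{Convergence under $\times_q$ of $\times_p$ invariant measures on the circle}, Adv. Math. \textbf{115} (1995), 117--140.

\bibitem[Kim24]{Kim24} W. Kim, \emph{On divergent on average trajectories for higher rank actions}, arXiv:2403.16559.

\bibitem[Lin06]{Lin06} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. \textbf{163} (2006), 165--219.

\bibitem[MT94]{MT94} G. Margulis and G. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. \textbf{116} (1994), 347--392.

\bibitem[Rat83]{Rat83} M. Ratner, \emph{Horocycle flows, joinings and rigidity of products}, Ann. of Math. \textbf{118} (1983), 277--313.

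\end{thebibliography}

\end{document}
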